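\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\GG}{\mathbb G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{Conjecture}{Conjecture}

\title[Nonzero exponents for typical partially hyperbolic systems]{Nonzero Lyapunov exponents for typical partially hyperbolic systems whose stable direction is large}
\author{Claude}
\date{Autonomous unpublished manuscript}

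\begin{document}

\begin{abstract}
Let $r\ge2$. We study volume-preserving $C^r$ diffeomorphisms with a partially hyperbolic splitting $E^s\oplus E^{cu}$ such that $\dim E^s\ge 100r$. We show that almost every such diffeomorphism, in the sense of prevalence, is Bernoulli and has pairwise distinct nonzero Lyapunov exponents, so that the volume is an SRB measure. In particular, nonuniform hyperbolicity is $C^r$ dense in this class. The bundle $E^{cu}$ may have any dimension, and no expansion, bunching or further domination is required of it. On the way we show that the Lyapunov exponents of a randomly perturbed map are three times differentiable in the mean square sense, and that each of them has an absolutely continuous distribution.
\end{abstract}

\maketitle

\section{Introduction}

According to the \emph{Palis conjecture} \cite{Pal}, the statistics of a typical smooth dynamical system are described by finitely many physical measures. An invariant probability measure $\mu$ is called \emph{physical} if its \emph{basin} has positive volume, the basin being the set of points at which the Birkhoff averages of every continuous function converge to its $\mu$-integral.

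For partially hyperbolic diffeomorphisms, most theorems in this direction assume that the central direction is nonuniformly hyperbolic \cite{ABV,BV,ADLP}. For instance, Alves, Dias, Luzzatto and Pinheiro \cite{ADLP} obtain finitely many SRB measures from a splitting $E^s\oplus E^{cu}$ and a weak form of expansion along $E^{cu}$ on a set of positive volume. Such theorems leave open whether the central direction of a typical system is hyperbolic at all. For conservative systems this is the problem of removing zero Lyapunov exponents; see \cite{SW,BDP,Pes07}. We solve it here in the $C^r$ topology, for conservative systems with a splitting $E^s\oplus E^{cu}$, under the single restriction that the dimension of $E^s$ be large compared with $r$.

\subsection{SRB measures}
Let $M$ be a closed connected smooth Riemannian manifold of dimension $d$, with normalized volume $m$. Fix an integer $r\ge2$, and let $\cD$ be the group of $C^r$ diffeomorphisms preserving $m$, with the $C^r$ topology. For $f\in\cD$ set
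\[
\Lambda_k(f)=\lim_{n\to\infty}\frac1n\int\log\|\wedge^kDf^n\|\,dm,\qquad 0\le k\le d.
\]
Then $\Lambda_0=\Lambda_d=0$. If $f$ is ergodic, its Lyapunov exponents are $\lambda_k=\Lambda_k-\Lambda_{k-1}$.

As in \cite{ADLP}, we require of an \emph{SRB measure} that it be ergodic, that all its exponents be nonzero, and that it be absolutely continuous along unstable manifolds. By Pesin's theory \cite{Pes77}, if $f\in\cD$ has no zero exponent and all its positive iterates are ergodic, then $m$ is an SRB measure and $(f,m)$ is Bernoulli.

\subsection{Hyperbolicity}
In high regularity, zero exponents may persist on a set of positive volume because of invariant tori \cite{Xia}. Partial hyperbolicity excludes this obstruction, and three methods have been used to remove zero exponents in its presence.

The first, due to Shub and Wilkinson \cite{SW}, is to compute the second derivative of an exponent along a family of maps. It applies near maps whose invariant bundles are sufficiently regular \cite{Rue,Dol,SVV}. The second uses perturbations which are small only in the $C^1$ topology, where the picture is by now very complete \cite{BB,BoV,BFP,ACW}; see also the announcement \cite{RH}. The third relies on the invariance principle. It gives $C^r$ density of nonuniform hyperbolicity in certain classes with a two-dimensional bunched centre \cite{Mar,LMY,CV}.

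The $C^r$ density of ergodicity has recently been announced for partially hyperbolic maps with a centre of any dimension; see \cite[Section 1.3]{RH}. Ergodicity does not rule out zero exponents, however, and these are our main concern.

\subsection{Partial hyperbolicity}
We call $f$ \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^{cu}$, a Riemannian metric and $\lambda<1$ such that, at every point,
\[
\|Df|_{E^s_x}\|<\lambda\qquad\text{and}\qquad \|Df|_{E^s_x}\|\cdot\|Df^{-1}|_{E^{cu}_{f(x)}}\|<\lambda .
\]
Let $\cP$ be the set of $f\in\cD$ which have such a splitting with
\begin{equation}\label{e.kappa}
\dim E^s\ge\kappa:=100\,r .
\end{equation}
This set is $C^1$ open in $\cD$ and invariant under conjugation. It contains the time-one maps of the geodesic flows of closed negatively curved manifolds of dimension greater than $\kappa$. It also contains the product of an \emph{arbitrary} conservative $C^r$ diffeomorphism with a sufficiently strong hyperbolic automorphism of a torus of large dimension.

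\subsection{Typical diffeomorphisms}
We use the notion of prevalence \cite{Chr,HSY}, in its usual form for noncommutative groups. A Borel set $\mathcal N\subset\cD$ is \emph{Haar null} if some compactly supported probability measure on $\cD$ gives zero mass to $g_1\mathcal Ng_2$ for all $g_1,g_2\in\cD$. A property holds for \emph{almost every} $f\in\cP$ if it holds on $\cP$ outside a Haar null set.

\begin{maintheorem}\label{thA}
Almost every $f\in\cP$ is Bernoulli with respect to $m$ and has $d$ pairwise distinct Lyapunov exponents, none of which is zero. In particular, $m$ is an SRB measure and is the only physical measure of $f$.
\end{maintheorem}

A Haar null set has empty interior, since any nonempty open set has a translate which meets the support of a given measure. This gives the following consequence.

\begin{maincorollary}\label{coB}
Every $f\in\cP$ is a $C^r$ limit of volume-preserving Bernoulli diffeomorphisms without zero Lyapunov exponents.
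\end{maincorollary}

By inversion, the same holds for splittings $E^{cs}\oplus E^u$ with $\dim E^u\ge100r$.

These results do not settle the whole problem. The constant $100$ has not been optimized, but the proof does need $\dim E^s$ to grow with $r$, and so it covers neither low dimensions nor $r=\infty$. It also says nothing about dissipative maps, or about openness of the conclusion. The following is therefore not proved here.

\begin{Conjecture}
Theorem \ref{thA} holds whenever $\dim E^s\ge1$.
\end{Conjecture}

\subsection{Distribution of the exponents}
The value zero plays no special role in the proof, and Theorem \ref{thA} comes from a more general statement.

\begin{maintheorem}\label{thC}
There is a compactly supported probability measure $\nu$ on $\cD$ such that the following holds for every $f_0\in\cD$.
\begin{enumerate}
\item For $\nu$-almost every $h$ with $hf_0\in\cP$, all positive iterates of $hf_0$ are ergodic.
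\item Let $\Lambda=\sum_{k=1}^{d-1}a_k\Lambda_k$, where the real numbers $a_k$ are not all zero. For every Borel set $E\subset\RR$ of zero Lebesgue measure,
\[
\nu\{h:\ hf_0\in\cP,\ \Lambda(hf_0)\in E\}=0 .
\]
\end{enumerate}
\end{maintheorem}

To deduce Theorem \ref{thA}, let $\mathcal N$ be the set of $f\in\cP$ which have a non-ergodic positive iterate, or at which one of the functions $\Lambda_k-\Lambda_{k-1}$ or $2\Lambda_k-\Lambda_{k-1}-\Lambda_{k+1}$ vanishes. This Borel set is invariant under conjugation, so its two-sided translates are right translates. They are $\nu$-null by Theorem \ref{thC}, and Pesin's theorem does the rest.

The proof of Theorem \ref{thC} shows that the second derivative of $\Lambda$ does not vanish, as in \cite{SW}. There are two obstacles. First, the exponents have no reason to be differentiable, or even continuous. Second, without domination the natural formula for the second derivative involves inverse squares of angles between Oseledets spaces, which need not be integrable. We deal with both by first adding a random perturbation made of independent bumps at all scales. Along an orbit segment without close returns, a further deformation of the map can be absorbed by the bumps, so that derivatives fall on their probability densities. A return to within distance $\delta$ forces us to use bumps of size $\delta$, at a cost of $\delta^{-r-1}$ per derivative. The stable bundle makes such a return an event of probability $O(\delta^\kappa)$. This is the only use of partial hyperbolicity, and it is the reason for \eqref{e.kappa}.

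Several ingredients have a history. Random perturbations with infinitely many parameters were used to study typical maps in \cite{Tsu,KH}, and random conservative bumps at a given scale are used in the $C^1$ setting in \cite{GE}. Moving derivatives onto densities is the basic device of Malliavin calculus. Section \ref{s.gaps} proves a variant of the gap estimates of \cite{AFGQ,BDQ}, by Furstenberg's unitary representation argument \cite{Fur}. The expansion in Section \ref{s.diff} is a form of the avalanche principle \cite{GS}.

The paper is arranged in the following way. Section \ref{s.random} constructs the random perturbation. Section \ref{s.rec} contains the estimate on close returns and the proof of ergodicity, and Section \ref{s.gaps} shows that singular values separate. The exponents are shown to be differentiable in Section \ref{s.diff}. We compute their second derivative along oscillating vector fields in Section \ref{s.osc}, and show that it cannot vanish in Section \ref{s.nondeg}. Theorem \ref{thC} is proved in Section \ref{s.prev}.

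\section{Random perturbations}\label{s.random}

\subsection{Cells}
Let $\GG$ be the group of affine maps $g(u)=Lu+b$ of $\RR^d$ with $\det L=1$. It is unimodular, with Haar measure $dL\,db$. We write $|g-\id|$ for the Euclidean norm of $(L-I,b)$.

An element $g$ close to the identity is the time-one map of a small affine vector field with zero divergence. Contract this field with the volume form, take a primitive which depends linearly on the field, and multiply it by a fixed cutoff function. This yields a divergence-free field which is unchanged on $\{|u|\le3\}$ and vanishes on $\{|u|\ge4\}$. Its time-one map $\hat g$ preserves volume, depends smoothly on $g$, agrees with $g$ on $\{|u|\le2\}$, and is the identity when $g$ is.

Fix finitely many smooth charts in which $m$ is Lebesgue measure \cite{Mos}, and compact subsets of their domains which cover $M$. For $j\ge j_0$, where $j_0$ is large, put
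\[
\delta_j=2^{-j}\qquad\text{and}\qquad\sigma_j=\delta_j^{\,r}.
\]
A \emph{cell} $\alpha$ of \emph{level} $j$ consists of one of the charts and a point $x_\alpha\in(\delta_j/d)\mathbb Z^d$ within $\delta_j$ of the corresponding compact set. Its \emph{coordinate} is $u=(x-x_\alpha)/\delta_j$, its \emph{core} is $\{|u|\le1\}$ and its \emph{support} is $\{|u|\le4\}$. The cores of level $j$ cover $M$, and a ball of radius $2\delta_j$ meets a bounded number of their supports.

We give the cells independent random elements $g_\alpha\in\GG$. At level $j$ their density with respect to Haar measure is
\begin{equation}\label{e.density}
p(g)=\text{const}\cdot\chi(g)^{20},\qquad \chi(g)=\max\{0,\,1-\sigma_j^{-2}|g-\id|^2\}.
\end{equation}
The constant is of order $\sigma_j^{-\dim\GG}$, and $\EE\,\chi(g_\alpha)^{-8}$ is bounded independently of $j$. Let $h_\alpha$ be the diffeomorphism given by $\hat g_\alpha$ in the coordinate of $\alpha$, and by the identity outside its support. Let $h_j$ be the composition, in a fixed order, of all the $h_\alpha$ of level $j$.

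Each factor of $h_j$ moves points by at most $C\sigma_j\delta_j$. Hence, in the course of the composition, a point $e$ stays within $C\sigma_j\delta_j$ of its initial position, and only cells whose supports meet $B(e,\delta_j)$ act on it. It follows that, in charts,
\[
\|h_j-\id\|_{C^q}\le C_q\,\sigma_j\delta_j^{1-q}\qquad(q\ge0),
\]
and likewise for the partial compositions and their inverses. In particular $\|h_j-\id\|_{C^{r+1/2}}\le C\delta_j^{1/2}$, which is summable. Therefore
\[
h_{\ge J}=h_J\circ h_{J+1}\circ h_{J+2}\circ\cdots
\]
converges in $\cD$, depends continuously on the variables $g_\alpha$, and tends uniformly to the identity as $J\to\infty$. Note that the coarse levels are applied last.

\subsection{Admissible pairs}
Let $f\in\cD$ and $J\ge j_0$. Denote by $(\Omega,\PP)$ the compact probability space of the variables $\omega=(g_\alpha)$ of levels $j\ge J$, and put
\[
f_\omega=h_{\ge J}\circ f .
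\]
The pair $(f,J)$ is \emph{admissible} if $f_\omega\in\cP$ for every $\omega\in\Omega$. \emph{From now until Section \ref{s.prev} we fix an admissible pair}, and consider only levels $j\ge J$. We write $h_{<j}=h_J\circ\dots\circ h_{j-1}$. The constants $c,C>0$ may depend on the pair, but not on $j$, $n$ or $\omega$.

For a cell $\alpha$ of level $j$ we write
\begin{equation}\label{e.factor}
f_\omega=H\circ h_\alpha\circ H',
\end{equation}
where $H$ is the composition of the factors applied after $h_\alpha$. These have level at most $j$, and $\sum\sigma_i<\infty$. Thus
\begin{equation}\label{e.H}
\text{in charts rescaled by $\delta_j^{-1}$, the derivatives of $H^{\pm1}$ of orders $1$ to $4$ are at most $C$.}
\end{equation}

Let $e_j(x)=h_{\ge j+1}(f(x))$. A cell of level $j$ is \emph{attached} to $x$ if its support meets $B(e_j(x),2\delta_j)$. The point $f_\omega(x)$ and the derivative $Df_\omega(x)$ depend on level $j$ only through the cells attached to $x$. A finite family of points is \emph{$j$-separated} if the mutual distances are at least $C_0\delta_j$. As the maps $e_j$ are uniformly bi-Lipschitz, we can fix $C_0$ so large that no cell is attached to two members of such a family.

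\subsection{The independent model}
Let $\varphi\in\cD$. The \emph{record} of length $n$ of an orbit of $\varphi f_\omega$ consists of its points $x_0,\dots,x_n$ and of the derivatives at $x_0,\dots,x_{n-1}$. In the \emph{independent model of level $j$} we replace $h_j$ by a new independent copy at each step, and keep the other levels fixed. When two orbits are considered, they use independent copies.

\begin{Lemma}\label{l.model}
Fix the levels other than $j$, two maps $\varphi,\varphi'\in\cD$ and two initial points. Consider the records of length $n$ of their orbits under $\varphi f_\omega$ and $\varphi'f_\omega$ respectively. Restricted to the event that $x_0,\dots,x_{n-1},x_0',\dots,x_{n-1}'$ are $j$-separated, their joint law is the same as in the independent model of level $j$. The same holds for a single orbit.
\end{Lemma}

\begin{proof}
Generate the records one step at a time, looking at each step only at the cells attached to the current point. As long as the points remain $j$-separated, none of these cells has been looked at before. So the step has the same conditional law as in the independent model.
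\end{proof}

We shall describe a step of the independent model from a point $x$ as follows. Let $\alpha$ be the first cell of level $j$ whose core contains $e_j(x)$, and draw all the other cells of level $j$. This determines $H$ and $H'$ in \eqref{e.factor}, and the coordinate $u$ of $H'(x)$, which satisfies $|u|\le3/2$. Now draw $g_\alpha$, and parametrize it by
\begin{equation}\label{e.yL}
(y,L)=(g_\alpha(u),Dg_\alpha).
\end{equation}
Haar measure becomes $dy\,dL$. The next point is $\varphi H(y)$, and the derivative is $D(\varphi H)(y)\,L\,DH'(x)$.

\section{Recurrence and ergodicity}\label{s.rec}

The main result of this section is the following.

\begin{Proposition}\label{p.ergodic}
For $\PP$-almost every $\omega$, all positive iterates of $f_\omega$ are ergodic.
\end{Proposition}

We begin with the estimate on close returns, which is used throughout the paper.

\begin{Lemma}\label{l.returns}
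The compact set $\{f_\omega\}$ has a $C^1$ neighbourhood $\mathcal U$ in $\cD$ such that, for $g\in\mathcal U$, $n\ge1$ and $\delta>0$,
\[
m\{x:\dist(g^n(x),x)<\delta\}\le C^n\delta^\kappa .
\]
The factor $C^n$ can be replaced by a constant which depends only on a bound for the $C^2$ norm of $g$.
\end{Lemma}

\begin{proof}
By compactness it is enough to work near a single element of $\cP$, with its adapted metric. Take a thin cone field around its bundle $E^s$. For all $C^1$ nearby $g$, the map $Dg^{-1}$ preserves this cone field and expands its vectors by at least $\lambda^{-1}$.

Cover $M$ by finitely many boxes, smoothly foliated by disks $D'$ of dimension $\dim E^s$ such that the concentric disks $D$ of twice the radius are tangent to the cones. By Fubini's theorem and the invariance of $m$, it suffices to bound the volume in $D'$ of the set where $\dist(g^{-n}(x),x)<\delta$.

Fix a small $\rho>0$ and take a maximal $\rho$-separated subset of $g^{-n}(D')$, for the intrinsic distance of $g^{-n}(D)$. The intrinsic balls $D_i$ of radius $\rho$ around its points cover $g^{-n}(D')$ and have bounded overlap. On each $D_i$ the intrinsic distance is at most $\lambda^{-1/2}$ times the distance in $M$, because the cones are thin and $\rho$ is small. If $y,y'\in D_i$ are both moved less than $\delta$ by $g^n$, then
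\[
\dist(y,y')\le2\delta+\dist(g^n(y),g^n(y'))\le 2\delta+\lambda^{1/2}\dist(y,y').
\]
Such points therefore lie in a ball of radius $C\delta$, and fill a proportion at most $C\delta^\kappa$ of $D_i$.

Now apply $g^n$ and sum over $i$. We lose only the distortion of the Jacobian of $g^n|_{D_i}$, which is trivially at most $C^n$. It is bounded independently of $n$ in terms of the $C^2$ norm of $g$, by the standard curvature and distortion estimates for uniformly expanded disks tangent to a dominated cone field; see \cite[Section 2]{ABV}.
\end{proof}

Let $\cV_1$ be a $C^1$ neighbourhood of the identity in $\cD$ such that $\varphi f_\omega\in\mathcal U$ for all $\varphi\in\cV_1$ and all $\omega$. Let $\cV_2$ consist of its elements at $C^2$ distance less than $1$ from the identity.

Fix $\omega$ and $\varphi,\varphi'\in\cV_1$, and start orbits of $\varphi f_\omega$ and $\varphi'f_\omega$ at independent $m$-distributed points. Then $x_t$ and $x'_{t'}$ are independent and $m$-distributed. Since $d\ge\kappa$, Lemma \ref{l.returns} gives
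\begin{equation}\label{e.sep}
(m\times m)\{x_0,\dots,x_{n-1},x'_0,\dots,x'_{n-1}\text{ are not $j$-separated}\}\le C_n\delta_j^\kappa,
\end{equation}
where $C_n=C^n$ in general and $C_n=Cn^2$ if $\varphi,\varphi'\in\cV_2$.

\begin{Lemma}\label{l.poincare}
If $\psi\in L^2(m)$ has mean zero, then $\|\EE(\psi\circ h_j)\|_2\le(1-c\,\sigma_j^2\delta_j^2)\|\psi\|_2$.
\end{Lemma}

\begin{proof}
Let $e\in M$ lie in the core of a cell $\alpha$ of level $j$. With probability bounded below, all the other cells near $e$ have $|g-\id|$ at most a small fixed multiple of $\sigma_j$. For $|u|\le3/2$, the density of $g_\alpha(u)$ is at least $c\sigma_j^{-d}$ on the ball of radius $\sigma_j/8$ around $u$. Hence the law of $h_j(e)$ dominates a fixed multiple of the normalized volume on $B(e,\rho)$, where $\rho=c\sigma_j\delta_j$. If $V(e)$ is the variance of $\psi$ on this ball, then
\[
\|\psi\|_2^2-\|\EE(\psi\circ h_j)\|_2^2=\int\operatorname{Var}\big(\psi(h_j(e))\big)\,dm(e)\ge c\int V\,dm .
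\]
Let $\bar\psi$ be a mollification of $\psi$ at scale $\rho/2$. Then $|\nabla\bar\psi|^2\le C\rho^{-2}V$ and $\|\psi-\bar\psi\|_2^2\le C\int V\,dm$. The Poincar\'e inequality for $\bar\psi$ gives $\|\psi\|_2^2\le C\rho^{-2}\int V\,dm$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.ergodic}]
Let $\psi$ be continuous with mean zero. For large $n$, choose $j$ so that $\sigma_j^2\delta_j^2$ is comparable to $n^{-1/2}$. Then $\delta_j^\kappa\le Cn^{-16}$. The transition operator of the independent model is the operator of Lemma \ref{l.poincare}, composed on both sides with volume-preserving maps. By Lemma \ref{l.model} and \eqref{e.sep},
\[
\Big|\,\EE\int(\psi\circ f_\omega^n)\,\psi\,dm\Big|\le\big((1-cn^{-1/2})^n+Cn^{-14}\big)\sup|\psi|^2\longrightarrow0 .
\]
Average over the multiples of an integer $q\ge1$. By the mean ergodic theorem, the projection of $\psi$ on the $f_\omega^q$-invariant functions vanishes almost surely. It remains to let $\psi$ run through a countable dense set.
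\end{proof}

\section{Gaps between singular values}\label{s.gaps}

For an isomorphism $A$ between $d$-dimensional Euclidean spaces, with singular values $\varsigma_1\ge\dots\ge\varsigma_d$, put $\varepsilon(A)=\max_k\varsigma_{k+1}/\varsigma_k$.

\begin{Proposition}\label{p.gaps}
For all $\varphi\in\cV_2$ and $n\ge1$,
\[
(\PP\times m)\big\{(\omega,x):\ \varepsilon\big(D(\varphi f_\omega)^n(x)\big)>\exp(-n^{1/20})\big\}\le Cn^{-40}.
\]
\end{Proposition}

The proof is by reduction to dimension two, and needs two lemmas. For an integer $N\ge1$ let
\[
S^+=\begin{pmatrix}1&1/N\\0&1\end{pmatrix},\qquad S^-=\begin{pmatrix}1&0\\1/N&1\end{pmatrix}.
\]

\begin{Lemma}\label{l.sl2}
Let $S_1,\dots,S_\ell$ be independent and uniform on $\{I,S^+,S^-\}$, and let $B_0,\dots,B_\ell$ be $2\times2$ matrices of determinant $\pm1$. Then $G=B_\ell S_\ell\cdots B_1S_1B_0$ satisfies $\EE\|G\|^{-1}\le(1-cN^{-2})^\ell$.
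\end{Lemma}

\begin{proof}
Let $\pi(G)\psi=\psi\circ G^{-1}$, a unitary operator on $L^2(\RR^2)$. The unit shears $(S^\pm)^N$ have no common invariant probability measure on the projective line. Hence there is $c>0$ such that every unit vector $\psi$ is moved at least $c$ by one of them. Otherwise, the projections of the measures $|\psi|^2dx$ would accumulate on such an invariant measure.

It follows that $\max_\pm\|\pi(S^\pm)\psi-\psi\|\ge c/N$, and so
\[
\big\|\tfrac13\big(\psi+\pi(S^+)\psi+\pi(S^-)\psi\big)\big\|^2\le1-\tfrac19\max_\pm\|\pi(S^\pm)\psi-\psi\|^2\le 1-cN^{-2}.
\]
Thus $\|\EE\,\pi(G)\|\le(1-cN^{-2})^\ell$. If $\psi$ is the normalized indicator function of the unit disk, then $\langle\pi(G)\psi,\psi\rangle\ge\|G\|^{-1}$.
\end{proof}

\begin{Lemma}\label{l.pivot}
Let $A$ be as above, let $1\le k<d$, and fix an orthonormal basis of the domain. There are coordinate subspaces $V\subset V'$, of dimensions $k-1$ and $k+1$, with the following property. If $G$ is the induced map $V'/V\to AV'/AV$, scaled to have determinant $\pm1$, then $\varsigma_{k+1}/\varsigma_k\le C\|G\|^{-2}$.
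\end{Lemma}

\begin{proof}
Order the basis $v_1,\dots,v_d$ so that each $Av_i$ is as far as possible from the span of $Av_1,\dots,Av_{i-1}$. This distance is at least $c\varsigma_i$, so $|Av_1\wedge\dots\wedge Av_i|\ge c\,\varsigma_1\cdots\varsigma_i$. Let $V$ and $V'$ be spanned by the first $k-1$ and the first $k+1$ vectors. Before scaling, the induced map has norm at most $C\varsigma_k$, and determinant at least $c\,\varsigma_k\varsigma_{k+1}$ in absolute value.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.gaps}]
We may assume that $n$ is large. Choose $j$ so that $\sigma_j^2$ is comparable to $n^{-9/10}$. Then $n^2\delta_j^\kappa=n^2\sigma_j^{100}\le Cn^{-43}$. By \eqref{e.sep} and Lemma \ref{l.model} we may work in the independent model of level $j$, with $x$ and the other levels fixed.

Fix subspaces $V\subset V'\subset T_xM$ of dimensions $k-1$ and $k+1$, and let $G$ be the scaled map induced on $V'/V$ by the first $n$ steps. We claim that
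\begin{equation}\label{e.G}
\EE\|G\|^{-1}\le\exp(-cn\sigma_j^2).
\end{equation}
Since $n\sigma_j^2\ge cn^{1/10}$, the proposition then follows from Markov's inequality, Lemma \ref{l.pivot}, and a union bound over the pairs of coordinate subspaces.

Take an integer $N$ comparable to a large multiple of $\sigma_j^{-1}$. Consider one step, described as in \eqref{e.yL}, and let $V_*\subset V_*'\subset\RR^d$ be the images of $V\subset V'$ at the point $u$. Let $S\in\{I,S^+,S^-\}$ act on the plane $V_*'\cap V_*^\perp$, in an orthonormal basis chosen measurably, and trivially on the orthogonal complement of this plane. Let $S_u\in\GG$ be the affine map which fixes $u$ and has this linear part.

If $|g-\id|\le\sigma_j/4$, then $|gS_u-\id|\le\sigma_j/2$. So the law \eqref{e.density} of $g_\alpha$ dominates $c_0$ times the law of $gS_u$, where $g$ is Haar-uniform on $\{|g-\id|\le\sigma_j/4\}$, the label $S$ is uniform and independent of $g$, and $c_0>0$ is a constant. We may therefore draw $g_\alpha$ by tossing a coin. With probability $c_0$ we take $gS_u$, and otherwise we use the normalized remainder of the law.

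The labels $S$ affect neither the orbit nor the images of $V$ and $V'$. Conditionally on all the other choices, $G$ is then a product as in Lemma \ref{l.sl2}, where $\ell$ is the number of successful tosses. Averaging over the tosses gives $\EE\|G\|^{-1}\le(1-c_0cN^{-2})^n$, which proves \eqref{e.G}.
\end{proof}

\section{Differentiability of the exponents}\label{s.diff}

From now on we fix a nontrivial combination $\Lambda=\sum_{k=1}^{d-1}a_k\Lambda_k$. Let $\mathcal X$ be the space of $C^\infty$ divergence-free vector fields, with the $C^\infty$ topology. For $X\in\mathcal X$ with flow $\varphi_s$, let $[X]$ be the largest norm, in our charts, of
\[
\partial_s^i\big(\varphi_s(x),D\varphi_s(x)\big)\big|_{s=0},\qquad x\in M,\quad 1\le i\le3 .
\]
This quantity will stay bounded for the rapidly oscillating fields of Section \ref{s.osc}, whose $C^2$ norms do not.

\begin{Proposition}\label{p.diff}
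For $X\in\mathcal X$, the map $s\mapsto\Lambda(\varphi_sf_\omega)\in L^2(\PP)$ is of class $C^3$ near $s=0$. Its second derivative at zero, denoted $Q(X)\in L^2(\PP)$, depends continuously on $X$.
\end{Proposition}

We first expand $\Lambda$ in a series. Let $A_t$ be a sequence of composable isomorphisms with $\|A_t^{\pm1}\|\le C$. For an interval $I=[a,b]$ of integers, with $|I|$ elements, put
\[
N_I=\sum_{k=1}^{d-1}a_k\log\|\wedge^k(A_b\cdots A_a)\|_{\rm HS},\qquad N_\emptyset=0 .
\]
Here the Hilbert--Schmidt norm is scaled so that isometries have norm one. Define
\[
\gamma_{[a,a]}=N_{[a,a]},\qquad \gamma_{[a,b]}=N_{[a,b]}-N_{[a+1,b]}-N_{[a,b-1]}+N_{[a+1,b-1]}\quad(a<b).
\]
By telescoping,
\begin{equation}\label{e.telescope}
N_I=\sum_{I'\subset I}\gamma_{I'},
\end{equation}
where the sum is over the nonempty subintervals of $I$.

\begin{Lemma}\label{l.gamma}
We have $|\gamma_{[a,b]}|\le C\,\varepsilon(A_{b-1}\cdots A_{a+1})$, where $\varepsilon=1$ for an empty product.
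\end{Lemma}

\begin{proof}
The case $a=b$ is clear. Otherwise, let $R$ be $\wedge^k(A_{b-1}\cdots A_{a+1})$ divided by its norm, and let $A=\wedge^kA_b$ and $B=\wedge^kA_a$. The norms of $R$, $AR$, $RB$ and $ARB$ are bounded away from $0$ and $\infty$. If $R$ had rank one, we would have $\|ARB\|\,\|R\|=\|AR\|\,\|RB\|$. It is within $C\varepsilon(A_{b-1}\cdots A_{a+1})$ of a map of rank one, and the estimate follows.
\end{proof}

For $g\in\cD$ take $A_t=Dg(g^t(x))$, and put $\Gamma_n(g)=\int\gamma_{[0,n-1]}\,dm$. For $g=\varphi f_\omega$ with $\varphi\in\cV_2$, Proposition \ref{p.gaps} and Lemma \ref{l.gamma} give
\begin{equation}\label{e.gamma}
|\gamma_I|\le C\qquad\text{and}\qquad\EE\int|\gamma_I|\,dm\le C|I|^{-40}.
\end{equation}
By \eqref{e.telescope} we have $\int N_{[0,n-1]}\,dm=\sum_{l\le n}(n-l+1)\Gamma_l$. Consequently
\begin{equation}\label{e.series}
\Lambda(\varphi f_\omega)=\sum_{n\ge1}\Gamma_n(\varphi f_\omega)\qquad\text{almost surely and in $L^2(\PP)$.}
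\end{equation}

\begin{Lemma}\label{l.terms}
Let $[X]\le K$. On any open interval where $\varphi_s\in\cV_1$, the map $s\mapsto\Gamma_n(\varphi_sf_\omega)\in L^2(\PP)$ is of class $C^3$, and its derivatives of order at most $3$ are bounded by a constant $C(n,K)$. On an open interval where $\varphi_s\in\cV_2$, they are bounded by $C(K)n^{-7/4}$.
\end{Lemma}

\begin{proof}
We use the standard criterion for mean square differentiability. Let $\Gamma(s)$ be a curve in a Hilbert space, and suppose that $\mathcal K(s,s')=\langle\Gamma(s),\Gamma(s')\rangle$ has continuous derivatives $\partial_s^i\partial_{s'}^{i'}\mathcal K$ for $i,i'\le3$. Then $\Gamma$ is of class $C^3$ and $\|\Gamma^{(i)}(s)\|^2=\partial_s^i\partial_{s'}^i\mathcal K(s,s)$.

In our case $\mathcal K(s,s')$ is the expectation of $\gamma\gamma'$ with respect to $\PP\times m\times m$. Here $\gamma$ and $\gamma'$ are the values of $\gamma_{[0,n-1]}$ on the record of $x$ under $\varphi_sf_\omega$ and on that of $x'$ under $\varphi_{s'}f_\omega$. Let $\cS_j$ be the event that $j$ is the least level at which the $2n$ points in \eqref{e.sep} are separated. This event is determined by the records. By \eqref{e.sep}, the events $\cS_j$ form a partition up to a null set, and
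\[
\operatorname{Prob}(\cS_j)\le C\,C_n\delta_j^\kappa .
\]
Write $\mathcal K=\sum_j\mathcal K_j$, where $\mathcal K_j$ is the expectation of $\gamma\gamma'1_{\cS_j}$. By Lemma \ref{l.model}, we may compute $\mathcal K_j$ in the independent model of level $j$.

Fix $(s_0,s_0')$ and consider a step of the first orbit, described as in \eqref{e.yL}. Put $\tau=s-s_0$ and $\theta_\tau=H^{-1}\varphi_\tau H$, so that $\varphi_sH=\varphi_{s_0}H\theta_\tau$. For small $\tau$, using $s$ instead of $s_0$ has the same effect on the record as replacing $(y,L)$ by
\[
T_\tau(y,L)=\big(\theta_\tau(y),\,D\theta_\tau(y)L\big).
\]
Since $\theta_\tau$ preserves volume, $T_\tau$ preserves $dy\,dL$. The same applies to the second orbit, with $\tau=s'-s_0'$. Thus $\mathcal K_j(s,s')$ is obtained from $\mathcal K_j(s_0,s_0')$ by replacing the density $p$ by $p\circ T_{-\tau}$ at each of the $2n$ steps, \emph{without changing the integrand}. In particular, $\mathcal K_j$ has continuous derivatives of the required orders.

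By \eqref{e.H} and the bound $[X]\le K$, the derivative of order $i\le3$ of $T_\tau$ at $\tau=0$ is at most $C(K)\delta_j^{-i}$. Hence, by \eqref{e.density},
\[
\big|\partial_\tau^i(p\circ T_{-\tau})|_{\tau=0}\big|\le C(K)(\sigma_j\delta_j)^{-i}\chi^{-i}p .
\]
Differentiating the product of the $2n$ densities, we find
\[
\partial_s^i\partial_{s'}^{i'}\mathcal K_j(s_0,s_0')=\EE\big(\gamma\gamma'1_{\cS_j}R\big),
\]
where the expectation now includes the initial points. The weight $R$ is a sum of at most $n^6$ terms. Each is bounded by $C(K)(\sigma_j\delta_j)^{-6}$ times a product of at most six factors $\chi^{-3}$, coming from different steps. These factors are independent and bounded in $L^2$, so $\|R\|_2\le C(K)n^6(\sigma_j\delta_j)^{-6}$. As $\gamma$ and $\gamma'$ are bounded, two applications of the Cauchy--Schwarz inequality give
\[
|\partial_s^i\partial_{s'}^{i'}\mathcal K_j|\le C(K)\,n^6\,\delta_j^{-6(r+1)}\,\operatorname{Prob}(\cS_j)^{1/4}\,\big(\EE\,|\gamma|1_{\cS_j}\big)^{1/4}.
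\]

The last two factors have the same values in the true system as in the independent model. Since $\kappa/4=25r>6(r+1)$, the sum over $j$ converges uniformly. This proves the first assertion. If $\varphi_{s_0},\varphi_{s'_0}\in\cV_2$, then $C_n=Cn^2$ and \eqref{e.gamma} applies, so the sum is at most $C(K)n^{6+1/2-10}=C(K)n^{-7/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.diff}]
For small $s$ we have $\varphi_s\in\cV_2$, so \eqref{e.series} may be differentiated three times term by term. Thus
\begin{equation}\label{e.Q}
Q(X)=\sum_{n\ge1}Q_n(X),\qquad\|Q_n(X)\|_2\le C(K)n^{-7/4}\quad\text{if }[X]\le K,
\end{equation}
where $Q_n(X)$ is the second derivative of $\Gamma_n(\varphi_sf_\omega)$ at zero. By the bound on third derivatives, $Q_n$ is a locally uniform limit of second difference quotients. These are continuous in $X$. Hence so are $Q_n$ and $Q$.
\end{proof}

\section{Oscillating perturbations}\label{s.osc}

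A rapidly oscillating field changes derivatives while hardly moving points. In this section we compute its effect in the limit.

Let $U$ be an open cube whose closure lies in one of our charts. Let $Y$ be a smooth divergence-free field on $\RR^d$ with compact support in $(0,1)^d$, and let $\Phi_s$ be its flow. For $z\in U$ write $z_t=f_\omega^t(z)$ and $A_t=Df_\omega(z_t)$. In this section and the next, $I$ ranges over the intervals which contain $-1$. There are $n$ of these with $|I|=n$.

A matrix $B\in SL(d,\RR)$ acts on $T_zM$ through the chart. Let $\gamma_I(B)$ be the value of $\gamma_I$ when $A_{-1}$ is replaced by $BA_{-1}$, and define
\begin{equation}\label{e.q}
q_I(z,\omega)=\partial_s^2\Big|_{s=0}\int_{(0,1)^d}\gamma_I\big(D\Phi_s(v)\big)\,dv .
\end{equation}
For each $I$, this function is bounded and continuous.

\begin{Proposition}\label{p.osc}
Let $Z\subset\Omega$ be a measurable set such that, for every $X\in\mathcal X$, we have $Q(X)=0$ almost everywhere on $Z$. Then, for every continuous $\psi$ with compact support in $U$,
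\[
\sum_{n\ge1}\ \sum_{|I|=n}\int\psi\,q_I\,dm=0\qquad\text{in }L^2(Z).
\]
\end{Proposition}

\begin{proof}
By linearity we may assume that $0\le\psi\le1$. Divide the chart into cubes $b+\rho(0,1)^d$ of small side $\rho$. Give them independent labels $\eta_b$, equal to $1$ and to $-1$ with probability $\psi(b)/2$ each, and to $0$ otherwise. Let $X=X_{\rho,\eta}$ equal $\eta_b\,\rho\,Y((x-b)/\rho)$ on each cube. There its flow is
\[
\varphi_s(x)=b+\rho\,\Phi_{\eta_bs}\big((x-b)/\rho\big).
\]
Hence $[X]\le K$, and $\varphi_s\in\cV_1$ for $|s|<s_1$, where $K$ and $s_1$ do not depend on $\rho$ or $\eta$. The finite average $\EE_\eta Q(X)$ vanishes on $Z$. By \eqref{e.Q}, it is therefore enough to prove, for each $n$, that
\begin{equation}\label{e.limit}
\EE_\eta Q_n(X_{\rho,\eta})\longrightarrow\sum_{|I|=n}\int\psi\,q_I\,dm\qquad\text{in $L^2(\PP)$, as $\rho\to0$.}
\end{equation}

Fix $n$, $\omega$ and $|s|<s_1$. Below, $O(\cdot)$ is uniform in everything except $n$, and $o(1)$ refers to $\rho\to0$. Let $x_t=f_\omega^t(x)$. For $1\le t\le n$, let $\tilde x_t=f_\omega(\varphi_sf_\omega)^{t-1}(x)$ be the point at which $\varphi_s$ is applied for the $t$-th time. Then $\dist(\tilde x_t,x_t)=O(\rho)$. Let $\eta_t$ be the label of the cube containing $\tilde x_t$, taken to be zero outside $U$, and let $v_t$ be the relative position of $\tilde x_t$ in this cube. Then
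\[
B_t:=D\varphi_s(\tilde x_t)=D\Phi_{\eta_ts}(v_t)=I+O(s).
\]

Up to $o(1)$, the value of $\gamma_{[0,n-1]}$ for $\varphi_sf_\omega$ at $x$ is its value $G(B_1,\dots,B_n)$ on the maps $B_t\,Df_\omega(x_{t-1})$. The function $G$ is smooth in the matrices. Write $G_0=G(I,\dots,I)$, and let $G_t(B_t)$ be the value of $G$ when all the matrices except the $t$-th are the identity. By Taylor's formula,
\[
G(B_1,\dots,B_n)-G_0=\sum_t\big(G_t(B_t)-G_0\big)+\sum_{t'<t}\beta_{t't}(B_{t'}-I,\,B_t-I)+O(s^3),
\]
where the $\beta_{t't}$ are bounded bilinear forms which do not depend on the labels.

By Lemma \ref{l.returns}, almost every $x$ is not periodic. For such $x$ and small $\rho$, the points $\tilde x_t$ lie in different cubes. Given $\eta_1,\dots,\eta_{t-1}$, the point $\tilde x_t$ is then determined, and $\eta_t$ is symmetric and is nonzero with probability $\psi(\tilde x_t)+o(1)$. So $B_t-I$ has conditional mean $O(s^2)$, and the bilinear terms have mean $O(s^3)$. The $t$-th term of the first sum has mean
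\[
\frac{s^2}2\,\EE_\eta\Big[\psi(\tilde x_t)\,\partial_\tau^2\big|_{\tau=0}G_t\big(D\Phi_\tau(v_t)\big)\Big]+O(s^3)+o(1).
\]

Now integrate in $x$. For fixed labels the map $x\mapsto\tilde x_t$ preserves $m$, and $x$ is within $O(\rho)$ of $f_\omega^{-t}(\tilde x_t)$. As $\rho\to0$, the relative position of an $m$-distributed point in its cube becomes uniform and independent of the point. So the integral of the bracket tends to $\int\psi\,q_I\,dm$, with $I=[-t,n-1-t]$. We have shown that
\[
\EE_\eta\Gamma_n(\varphi_sf_\omega)-\Gamma_n(f_\omega)=\frac{s^2}2\sum_{|I|=n}\int\psi\,q_I\,dm+O(s^3)+o(1).
\]
By bounded convergence this also holds in $L^2(\PP)$.

On the other hand, by Lemma \ref{l.terms} the left side equals $\frac{s^2}2\EE_\eta Q_n(X)+O(s^3)$ in $L^2(\PP)$. The linear term is absent because $X$ and $-X$ have the same law. Dividing by $s^2$, and letting first $\rho\to0$ and then $s\to0$, we obtain \eqref{e.limit}.
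\end{proof}

\section{Nondegeneracy}\label{s.nondeg}

\begin{Proposition}\label{p.nondeg}
Every set $Z$ as in Proposition \ref{p.osc} has $\PP(Z)=0$.
\end{Proposition}

The idea is to replace $\psi$ in Proposition \ref{p.osc} by a weight which depends on $\omega$. The weight will select the points where the flags determined by the past and by the future are close to a prescribed transverse pair. We need three lemmas, the first two of which use the following way of varying a derivative without moving the orbit.

\subsection{Resampling}\label{ss.resample}
Fix $z\in M$ and a level $j$. Let $\alpha$ be the first cell of level $j$ whose core contains $h_{<j}^{-1}(z)$. With $H$ as in \eqref{e.factor}, let $y$ be the coordinate of $H^{-1}(z)$. Neither $\alpha$ nor $y$ depends on $g_\alpha$. We parametrize $g_\alpha$ by $u=g_\alpha^{-1}(y)$ and by its linear part $L$. Haar measure becomes $du\,dL$.

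Suppose that $z_{-n},\dots,z_{n-1}$ are $j$-separated. Then $\alpha$ is attached to $z_{-1}$ and to no other of these points. If we change $L$, keeping $u$ and the other cells fixed, then $h_\alpha$ still sends $u$ to $y$. So these points do not change, and neither do the $A_t$ with $-n\le t<n$ and $t\ne-1$. Moreover
\begin{equation}\label{e.ALA}
A_{-1}=A'LA'',
\end{equation}
where $A'$ and $A''$ do not depend on $L$ and are uniformly bounded together with their inverses. In particular, the event that the points are $j$-separated does not depend on $L$.

If the orbit segments of two points $z$ and $z'$ are jointly $j$-separated, the corresponding cells are far apart. We can then vary their linear parts $L$ and $L'$ simultaneously, and each affects only its own segment.

\subsection{Weights}
Let $W(z,\omega)$ be a measurable function which vanishes for $z\notin U$. We call it an \emph{$(n,K)$-weight} if $|W|\le K$ and the following holds for every $j$. Whenever the segments of $z$ and $z'$ over the times $[-n,n-1]$ are jointly $j$-separated, $W(z,\omega)$ does not depend on $L'$, and it is a $C^2$ function of $L$ with derivatives bounded by $K$. For example, a function $\psi(z)$ supported in $U$ is a $(1,\sup|\psi|)$-weight.

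\begin{Lemma}\label{l.weights}
If $W$ is an $(n,K)$-weight and $|I|\ge n$, then
\[
\Big\|\int Wq_I\,dm\Big\|_{L^2(\PP)}\le CK|I|^{-4},
\]
where $C$ depends on $Y$ but not on $n$.
\end{Lemma}

\begin{proof}
Let $l=|I|$. The square of the norm is the expectation of $Wq_I\,W'q_I'$ with respect to $\PP\times m\times m$, where primes denote values at $z'$. Let $\cS_j$ be the event that $j$ is the least level at which the segments of $z$ and $z'$ over the times $[-l,l-1]$ are jointly separated. By \eqref{e.sep} and the invariance of $m$, its probability is at most $Cl^2\delta_j^\kappa$.

The event $\cS_j$ does not depend on $L$ or $L'$. On it we integrate first over these two variables, and the integral factors. Regard $\gamma_I$ as a function of $L\in SL(d,\RR)$ through \eqref{e.ALA}. Replacing $A_{-1}$ by $D\Phi_s(v)A_{-1}$ amounts to replacing $L$ by $B_sL$, where $B_s=A'^{-1}D\Phi_s(v)A'$. By the invariance of Haar measure,
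\[
\int\partial_s^2\big[\gamma_I(B_sL)\big]\,(Wp)(L)\,dL=\int\gamma_I(L)\,\partial_s^2\big[(Wp)(B_s^{-1}L)\big]\,dL .
\]
At $s=0$ the last derivative is at most $CK\sigma_j^{-2}\chi^{-2}p$ in absolute value. The same holds for $L'$. Using the Cauchy--Schwarz inequality twice, and then \eqref{e.gamma}, we bound the square of the norm by
\[
CK^2\sum_j\sigma_j^{-4}\,\EE\big(1_{\cS_j}|\gamma_I\gamma_I'|\,\chi^{-2}\chi'^{-2}\big)\le CK^2\sum_j\sigma_j^{-4}(l^2\delta_j^\kappa)^{1/4}\,l^{-10}\le CK^2l^{-9}.\qedhere
\]
\end{proof}

\subsection{Flags}
For $1\le k<d$ let $R_k=\wedge^kDf_\omega^n(z_{-n})$ and $T_k=\wedge^kDf_\omega^n(z)$. We encode the past and the future of $z$ by the endomorphisms
\[
P_k^n=\frac{R_kR_k^*}{\tr(R_kR_k^*)},\qquad F_k^n=\frac{T_k^*T_k}{\tr(T_k^*T_k)}
\]
of $\wedge^kT_zM$. Together they define a point $\xi_n(z,f_\omega)=(z,(P_k^n),(F_k^n))$ of a vector bundle $\mathcal E$ over $M$.

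For $\xi=(z,(P_k),(F_k))\in\mathcal E$ with $z\in U$ and all $\tr(F_kP_k)>0$, put
\[
\mathfrak q(\xi)=\frac12\sum_ka_k\,\partial_s^2\Big|_{s=0}\int_{(0,1)^d}\log\tr\big(F_k\,B_kP_kB_k^*\big)\,dv,\qquad B_k=\wedge^kD\Phi_s(v).
\]
This is a continuous function on an open subset of $\mathcal E$. By \eqref{e.telescope} and \eqref{e.q},
\begin{equation}\label{e.partial}
\sum_{I\subset[-n,n-1]}q_I(z,\omega)=\mathfrak q\big(\xi_n(z,f_\omega)\big).
\end{equation}

We call $\xi$ a \emph{transverse pair} if all $\tr(F_kP_k)$ are positive and there are complete flags $(V_k)$ and $(V_k')$ in $T_zM$ such that $P_k$ and $F_k$ are the orthogonal projections on the lines $\wedge^kV_k$ and $\wedge^kV_k'$.

\begin{Lemma}\label{l.flags}
For $\PP\times m$ almost every $(\omega,z)$, the sequence $\xi_n(z,f_\omega)$ converges to a transverse pair $\xi(z,\omega)$.
\end{Lemma}

\begin{proof}
By Proposition \ref{p.gaps} and the Borel--Cantelli lemma, almost surely $\varepsilon(Df_\omega^n(z))$ and $\varepsilon(Df_\omega^n(z_{-n}))$ are at most $\varepsilon_n=\exp(-n^{1/20})$ for all large $n$. After normalization, $R_k$ and $T_k$ are then within $C\varepsilon_n$ of maps of rank one.

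It follows that $P_k^n$ and $F_k^n$ are within $C\varepsilon_n$ of the projections associated with the flags of singular directions. It also follows that they change by at most $C\varepsilon_n$ when $n$ increases by one. Indeed, composition on the right does not change the image of a map of rank one, and composition on the left does not change its kernel. So they converge to projections $P_k$ and $F_k$ associated with two flags, with an error $o(\exp(-n^{1/30}))$.

To prove transversality, it is now enough to show that the event
\[
\tr(F_k^nP_k^n)\le\exp(-n^{1/30})
\]
has probability tending to zero. Choose $j$ with $\delta_j$ comparable to $1/n$. By \eqref{e.sep}, we may restrict to the event that $z_{-n},\dots,z_{n-1}$ are $j$-separated.

By \eqref{e.ALA} we can write $T_kR_k=T(\wedge^kL)R$, where $T$ and $R$ are exterior powers which do not depend on $L$. Taking their top singular vectors, we get unit decomposable $k$-vectors $w$ and $w'$, independent of $L$, such that
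\[
\tr(F_k^nP_k^n)\ge c\,\langle w',(\wedge^kL)w\rangle^2 .
\]
After multiplying $L$ by rotations on both sides, this scalar product becomes the leading $k\times k$ minor of $L$. The minor is a nonzero analytic function on $SL(d,\RR)$. So, in a fixed compact set, it has absolute value at most $t$ on a set of Haar measure at most $Ct^c$. The density of $(u,L)$ is bounded by a power of $n$. The probability in question is therefore at most $n^C\exp(-cn^{1/30})+o(1)$.
\end{proof}

\begin{Lemma}\label{l.nonzero}
For every transverse pair $\xi$ over $U$, the field $Y$ can be chosen so that $\mathfrak q(\xi)\ne0$.
\end{Lemma}

\begin{proof}
By transversality there is a basis $e_1,\dots,e_d$ such that $V_k$ is spanned by $e_1,\dots,e_k$ and $(V_k')^\perp$ by $e_{k+1},\dots,e_d$. We use it as a basis of $\RR^d$. Then $\tr(F_kB_kP_kB_k^*)$ is a constant times the square of the leading $k\times k$ minor of $D\Phi_s$. We have
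\[
D\Phi_s=I+s\,DY+\tfrac12s^2D(DY\cdot Y)+O(s^3),
\]
and the entries of $D(DY\cdot Y)$ have integral zero. Expanding the logarithm of the minor and integrating by parts, we obtain
\[
\mathfrak q(\xi)=-\sum_ka_k\int\sum_{i,l\le k}\partial_lY_i\,\partial_iY_l\,dv=-\sum_ka_k\int(\partial_1Y_1+\dots+\partial_kY_k)^2\,dv .
\]
Choose $k$ with $a_k\ne0$ and a nonzero smooth function $\zeta$ with compact support in $(0,1)^d$. Let $Y=(\partial_{k+1}\zeta)e_k-(\partial_k\zeta)e_{k+1}$. This field is divergence-free, and only the $k$-th term of the sum survives. Hence $\mathfrak q(\xi)=-a_k\int(\partial_k\partial_{k+1}\zeta)^2\,dv\ne0$.
\end{proof}

\subsection{Proof of Proposition \ref{p.nondeg}}
Suppose that $\PP(Z)>0$, and let $\mu$ be the image of $m\times\PP|_Z$ under the map $\xi$ of Lemma \ref{l.flags}. Take a transverse pair $\xi_*$ in the support of $\mu$, a cube $U$ around its base point, and $Y$ as in Lemma \ref{l.nonzero}. Let $G\ge0$ be a smooth function on $\mathcal E$ with $G(\xi_*)>0$, whose support is a compact set on which $\mathfrak q$ is defined and has the sign of $\mathfrak q(\xi_*)$. Then $G\mathfrak q$, extended by zero, is bounded and continuous, and
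\begin{equation}\label{e.nonzero}
\int G\mathfrak q\,d\mu\ne0 .
\end{equation}

Fix $n$. We would like to use $G(\xi_n(z,f_\omega))$ as a weight, but it may not be smooth enough in $z$. So take a large level $j_1$, and a $C^\infty$ diffeomorphism $\tilde f$ within $\delta_{j_1}^2$ of $f$ in the $C^1$ distance. It need not preserve volume. Put
\[
\tilde f_\omega=h_J\circ\dots\circ h_{j_1}\circ\tilde f,\qquad W(z,\omega)=G\big(\xi_n(z,\tilde f_\omega)\big).
\]

\smallskip
\emph{Step 1: for large $j_1$, the function $W$ is an $(n,K)$-weight, with $K$ independent of $n$ and $j_1$.}
For $j>j_1$ there is nothing to check, since $W$ does not depend on level $j$. Let $j\le j_1$, and suppose that the segments of $z$ and $z'$ are jointly $j$-separated.

Over the times $[-n,n]$, the orbits of $z$ under $\tilde f_\omega$ and $f_\omega$ are within $C^n\delta_{j_1}^2$ of each other, and so are the points at which $h_j$ is applied. For large $j_1$ this is less than $\delta_j$. Hence the only cells of level $j$ which act at time $t$ on the $\tilde f_\omega$-orbit are attached to $z_t$. In particular, $W$ does not depend on $L'$, and the cell $\alpha$ acts only at time $-1$.

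The factors applied after $h_\alpha$ are the same for $\tilde f_\omega$ as for $f_\omega$. So at time $-1$ the cell again acts at the point $u$. Changing $L$ from a value $L_0$ thus fixes the $\tilde f_\omega$-orbit segment and the $F_k^n$. It replaces $P_k^n$ by $BP_k^nB^*/\tr(BP_k^nB^*)$, where $B=\wedge^k(A'LL_0^{-1}A'^{-1})$. As $P_k^n$ is positive with trace one, this expression has uniformly bounded derivatives in $L$.

\smallskip
\emph{Step 2: the series $\sum_I\int Wq_I\,dm$ vanishes in $L^2(Z)$.}
By Lemma \ref{l.weights}, the series converges absolutely in $L^2(\PP)$. The function $W(\cdot,\omega)$ is supported in a fixed compact subset of $U$, and each of its derivatives is bounded uniformly in $\omega$. Its Fourier series, multiplied by a cutoff function, gives
\[
W(z,\omega)=\sum_iw_i(\omega)\psi_i(z),\qquad\sum_i\sup|w_i|<\infty,
\]
where the $\psi_i$ are continuous, compactly supported in $U$ and bounded by $1$. By Proposition \ref{p.osc} and Lemma \ref{l.weights},
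\[
\Big\|\sum_{|I|\le l}\int\psi_iq_I\,dm\Big\|_{L^2(Z)}=\Big\|\sum_{|I|>l}\int\psi_iq_I\,dm\Big\|_{L^2(Z)}\le Cl^{-2}.
\]
Multiply by $w_i$, sum over $i$, and let $l\to\infty$.

\smallskip
\emph{Step 3: conclusion.}
An interval which contains $-1$ and is not contained in $[-n,n-1]$ has more than $n$ elements. By Steps 1 and 2, Lemma \ref{l.weights} and \eqref{e.partial},
\[
\Big\|\int W\,\mathfrak q\big(\xi_n(z,f_\omega)\big)\,dm\Big\|_{L^2(Z)}\le\sum_{|I|>n}CK|I|^{-4}\le CKn^{-2}.
\]
For fixed $n$, the function $\mathfrak q(\xi_n)$ is bounded, and $W$ tends uniformly to $G(\xi_n(z,f_\omega))$ as $j_1\to\infty$. Hence
\[
\Big|\int_Z\int(G\mathfrak q)\big(\xi_n(z,f_\omega)\big)\,dm\,d\PP\Big|\le CKn^{-2}.
\]
Letting $n\to\infty$ and using Lemma \ref{l.flags}, we get $\int G\mathfrak q\,d\mu=0$. This contradicts \eqref{e.nonzero}. \qed

\section{Prevalence}\label{s.prev}

It remains to prove Theorem \ref{thC}. We no longer fix an admissible pair. We enlarge the random perturbation so that it can be moved in a dense set of directions.

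Let $X_1,X_2,\dots$ be a dense sequence in $\mathcal X$, with flows $\varphi^i_s$, and fix a metric on $\mathcal X$. Choose numbers $\tau_i>0$ which decrease so fast that, for all $t=(t_i)$ with $|t_i|\le\tau_i$, the compositions
\[
\Psi_{>i}=\varphi^{i+1}_{t_{i+1}}\circ\varphi^{i+2}_{t_{i+2}}\circ\cdots
\]
converge uniformly in the $C^\infty$ topology, and the pull-back $\Psi_{>i}^*X_i$ is within $1/i$ of $X_i$. For every $t$, the fields $\Psi_{>i}^*X_i$ are then still dense in $\mathcal X$. Let the $t_i$ be uniform on $[-\tau_i,\tau_i]$, independent of each other and of the cells. We define $\nu$ as the law of
\[
h=\Psi_{>0}\circ h_{\ge j_0}.
\]
It has compact support in $\cD$.

\begin{proof}[Proof of Theorem \ref{thC}]
Fix $f_0\in\cD$. For $J\ge j_0$ split the variables as $(\vartheta,\omega)$, where $\omega$ consists of the levels $j\ge J$, and $\vartheta$ consists of $t$ and the levels $j<J$. Write
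\[
h=\Theta\circ h_{\ge J},\qquad\Theta=\Psi_{>0}\circ\bar h,\qquad\bar h=h_{j_0}\circ\dots\circ h_{J-1}.
\]
Then $hf_0$ is conjugate to $f_\omega=h_{\ge J}\circ f$, where $f=f_0\Theta$.

Let $\mathcal A_J$ be the set of $\vartheta$ for which $(f_0\Theta,J)$ is admissible. It is open. If $hf_0\in\cP$, then $f_0h\in\cP$, and $\vartheta\in\mathcal A_J$ for all large $J$. This is because $f_0\Theta\to f_0h$, while all possible values of $h_{\ge J}$ tend uniformly to the identity. It is therefore enough to prove both assertions on the event $\{\vartheta\in\mathcal A_J\}$, for each fixed $J$. The first then follows from Proposition \ref{p.ergodic} and Fubini's theorem.

For the second, suppose that
\[
Z=\{(\vartheta,\omega):\ \vartheta\in\mathcal A_J,\ \Lambda(hf_0)\in E\}
\]
has positive probability. Increasing $t_i$ by $s$ replaces $\Theta$ by $\Theta\varphi_s$, where $\varphi_s$ is the flow of
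\[
X_i'=\bar h^*\,\Psi_{>i}^*X_i .
\]
So it replaces $hf_0$ by a conjugate of $\varphi_sf_\omega$. Since $\bar h$ is smooth and preserves volume, the fields $X_i'$ are dense in $\mathcal X$ for every $\vartheta$.

Fix $i$ and all the coordinates of $\vartheta$ except $t_i$. By Proposition \ref{p.diff}, the map $t_i\mapsto\Lambda(hf_0)\in L^2(\PP)$ is of class $C^3$ on the open set where $\vartheta\in\mathcal A_J$. Its second derivative is $Q_\vartheta(X_i')$, where $Q_\vartheta$ refers to the pair $(f_0\Theta,J)$. Write this map as an iterated integral of its second derivative, and apply Fubini's theorem. We find that, for almost every $\omega$, the function $t_i\mapsto\Lambda(hf_0)$ agrees almost everywhere with a $C^1$ function $\ell$ such that $\ell'$ is locally absolutely continuous and $\ell''=Q_\vartheta(X_i')(\omega)$ almost everywhere.

Since $E$ has measure zero, $\ell'=0$ almost everywhere on $\ell^{-1}(E)$. Hence also $\ell''=0$ almost everywhere on that set. It follows that, for almost every $\vartheta\in\mathcal A_J$ and every $i$, the function $Q_\vartheta(X_i')$ vanishes almost everywhere on the section $Z_\vartheta$.

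Choose such a $\vartheta$ with $\PP(Z_\vartheta)>0$. By the continuity of $Q_\vartheta$, we have $Q_\vartheta(X)=0$ almost everywhere on $Z_\vartheta$ for every $X\in\mathcal X$. This contradicts Proposition \ref{p.nondeg}.
\end{proof}

\end{document}
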